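\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\bP{\mathbb P}
\def\bE{\mathbb E}
\def\cO{\mathcal O}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\Aa{\mathscr A}
\def\Fl{\mathrm{Fl}}

\title{On jet differentials of hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to an absolute constant factor, the largest negative twist of a logarithmic jet differential on the complement of $q\ge Cn$ hyperplanes in general position in $\bP^n$. It has order $q/n$ per unit of weight, against $q/n^2$ for Cartan's Wronskian, and symmetric differentials already attain it. We deduce that a number of general hyperplanes linear in $n$ makes the orbifold cotangent bundle ample modulo the boundary for all multiplicities at least two, and yields a second main theorem truncated at level one. For $n+2$ hyperplanes we show that the Wronskian is optimal among jet differentials of all orders.
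\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{secIntro}

Let $\Aa=\{H_1,\ldots,H_q\}$ be an arrangement of $q\ge n+2$ hyperplanes in the complex projective space $\bP^n$, $n\ge2$, given by linear forms $\ell_1,\ldots,\ell_q$. We assume that $\Aa$ is in \emph{general position}, that is, any $n+1$ of the forms are linearly independent. We write $D=\sum H_i$ and $U=\bP^n\setminus D$. We say that a property holds for a \emph{general} arrangement if it holds on a non-empty Zariski open set of arrangements.

Denote by $E_{k,m}$ the bundle of logarithmic jet differentials of order $k$ and weight $m$ on $(\bP^n,D)$. Thus $E_{1,m}=S^m\Omega(\log D)$. Set
$$
\theta_k(\Aa)=\sup\Big\{\frac am\ \Big|\ m\ge1,\ H^0(\bP^n,E_{k,m}\otimes\cO(-a))\ne0\Big\},\qquad \theta(\Aa)=\sup_k\theta_k(\Aa).
$$
Up to sign and normalization, these are logarithmic versions of the jet thresholds of \cite{DEG}. They measure the strength of the method of jet differentials. For instance, if $f$ is a map from a smooth projective curve of genus $g$ to $\bP^n$, with image not in $D$, and a section of $E_{k,m}\otimes\cO(-a)$ does not vanish along $f$, then
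\begin{equation}\label{eqBasic}
a\deg f\le m\,\big(2g-2+\#f^{-1}(D)\big).
\end{equation}

The classical example is the Wronskian of Cartan \cite{Ca}, which gives
\begin{equation}\label{eqCartan}
\theta_n(\Aa)\ge (q-n-1)\Big/\binom{n+1}{2}.
\end{equation}
It is the source of the constants quadratic in $n$ in the $abc$ theorem of Brownawell--Masser and Voloch \cite{BM,Vo}, and in the theorem of Fujimoto and Ru on Gauss maps \cite{Fu,Ru}. The algebraic Morse inequality produces symmetric differentials, but again with a ratio $a/m$ of order $q/n^2$. We know of no better order of magnitude in the literature for general arrangements. Our main result gives the true order as soon as $q/n$ exceeds a constant.

\begin{theorem}\label{thmMain}
There is an absolute constant $C$ such that, for all $n\ge2$ and every arrangement $\Aa$ of $q\ge Cn$ hyperplanes in general position in $\bP^n$,
$$
\frac{q}{Cn}\ \le\ \theta_1(\Aa)\ \le\ \theta(\Aa)\ \le\ \frac{q-n-1}{n}.
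$$
\end{theorem}

The upper bound follows from the known stability of $\Omega(\log D)$; the lower bound is the new part. For a general arrangement we also control the base locus and the poles. A more precise version of the next statement is Theorem \ref{thmGen2}.

\begin{theorem}\label{thmGen}
For every $0<\epsilon<1$ there is a constant $C_\epsilon$ with the following property. Let $\Aa$ be a general arrangement of $q\ge C_\epsilon n$ hyperplanes in $\bP^n$. Then there are positive integers
$$
\mu,\qquad m\le C_\epsilon n\mu,\qquad a\ge(1-\epsilon)q\mu,
$$
and sections of $S^m\Omega(\log D)\otimes\cO(-a)$ with poles of order at most $\mu$ along each $H_i$, which have no common zero among the non-zero tangent vectors of $U$.
\end{theorem}

This solves the problem of small multiplicities for orbifolds supported on general arrangements. Let $\Delta=\sum(1-1/e_i)H_i$ with $e_i\in\{2,3,\ldots,\infty\}$. Cartan's second main theorem is truncated at level $n$, so it gives no information on $(\bP^n,\Delta)$ when all $e_i\le n$. Campana, Darondeau and Rousseau \cite{CDR} introduced orbifold jet differentials, which reach such cases; see also \cite{CDDR} for existence results. Darondeau and Rousseau \cite{DR} proved that the orbifold cotangent bundle is ample modulo the boundary for $q\ge\binom{n+2}2$ general hyperplanes with multiplicities at least $2n+2$. They also proved that it is big for a multiplicity $e\ge3$ and $q\ge2n(\frac{2n}{e-2}+1)$. D\'erand \cite{De} obtained ampleness modulo the boundary with a linear number of hyperplanes, for multiplicities which still grow with $n$. We remove the condition on the multiplicities while keeping the number of hyperplanes linear.

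\begin{corollary}\label{corOrb}
There is an absolute constant $C$ such that for a general arrangement of $q\ge Cn$ hyperplanes in $\bP^n$:

(i) The orbifold cotangent bundle of $(\bP^n,\Delta)$ is ample modulo the boundary, for all multiplicities $e_i\ge2$.

(ii) A holomorphic map $f:\C\to\bP^n$ is constant if each $\ell_i(f)$ either vanishes identically or has no simple zero. In particular, for every $e\ge2$, the Fermat cover
$$
\{[z]\in\bP^{q-1}\mid (z_1^e,\ldots,z_q^e)=(\ell_1(x),\ldots,\ell_q(x))\text{ for some }x\}
$$
is Kobayashi hyperbolic.
\end{corollary}

The linear growth of $q$ is optimal: for $q\le 2n$ the bundle in (i) is not even big, see Remark \ref{rmkSharp}.

For an entire curve $f$, let $T_f(r)$ be its characteristic function, and let $N^{[1]}_f(r,H)$ be the counting function of $f^{-1}(H)$ without multiplicities.

\begin{corollary}\label{corSMT}
Let $\epsilon$ and $\Aa$ be as in Theorem \ref{thmGen}.

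(i) For every non-constant holomorphic map $f:\C\to\bP^n$ with image not in $D$,
$$
(1-\epsilon)\,q\,T_f(r)\le\sum_{i=1}^qN_f^{[1]}(r,H_i)+o(T_f(r))
$$
as $r\to\infty$ outside a set of finite measure.

(ii) For every non-constant map $f$ from a smooth projective curve of genus $g$ to $\bP^n$ with image not in $D$,
$$
(1-\epsilon)\,q\deg f\le\sum_{i=1}^q\#f^{-1}(H_i)+C_\epsilon n\max(0,2g-2).
$$
\end{corollary}

No non-degeneracy of $f$ is assumed. For algebraic curves, a stronger inequality than (ii) is known outside a countable union of proper closed sets of arrangements \cite{Ch,PR}; the point of (ii) is that it holds on a Zariski open set. For recent work on second main theorems in dimension two, see \cite{Surf}.

The Gauss map of a complete non-flat minimal surface in $\mathbb R^{n+1}$ omits at most $\binom{n+2}2$ hyperplanes in general position, and this is attained for infinitely many $n$ by special arrangements \cite{Fu,Ru}. For general arrangements the bound becomes linear:

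\begin{corollary}\label{corGauss}
There is an absolute constant $C$ such that a general arrangement of $q\ge Cn$ hyperplanes in $\bP^n$ meets the Gauss image of every complete non-flat minimal surface immersed in $\mathbb R^{n+1}$.
\end{corollary}

The gain over the Wronskian does not persist for all $q$. For the smallest number of hyperplanes we find the exact threshold.

\begin{theorem}\label{thmPants}
If $q=n+2$, then $\theta(\Aa)=\theta_n(\Aa)=1/\binom{n+1}2$.
\end{theorem}

Thus no inequality of the form (\ref{eqBasic}), whatever the order of the jets, improves the constant of \cite{BM,Vo}.

\begin{remark}
We do not compute the constants $C$ and $C_\epsilon$, and we do not determine the order of $\theta(\Aa)$ in the range $n+2<q<Cn$.
\end{remark}

The differentials come from Demailly's holomorphic Morse inequalities \cite{Dem85}, applied on a blow-up of the variety of point-line flags and averaged over a random arrangement. The algebraic Morse inequality compares two curvature forms through a trace. We estimate the least eigenvalue instead, and this accounts for the factor $n$. Probabilistic estimates of Morse integrals go back to \cite{Dem11}, where the random object is a jet of high order. The base points are then removed by differentiating with respect to parameters, an idea taken from \cite{EKL} and \cite{Siu}.

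Section \ref{secPre} describes symmetric differentials by polynomials on the flag variety. Section \ref{secRandom} contains the existence result. Theorems \ref{thmMain} and \ref{thmPants} are proved in Section \ref{secGP}, Theorem \ref{thmGen} in Section \ref{secGen}, and the corollaries in Section \ref{secApp}.

\section{Jet differentials and flags}\label{secPre}

Choose local coordinates $z_1,\ldots,z_n$ in which $D=\{z_1\cdots z_r=0\}$. A local section of $E_{k,m}$ is a polynomial with holomorphic coefficients in the symbols
$$
z_j^{(s)}/z_j\quad(j\le r),\qquad z_j^{(s)}\quad(j>r),\qquad 1\le s\le k,
$$
which is homogeneous of weight $m$ when an $s$-th derivative has weight $s$. The bundle $E_{k,m}$ has a filtration with graded pieces
\begin{equation}\label{eqGr}
S^{m_1}\Omega(\log D)\otimes\cdots\otimes S^{m_k}\Omega(\log D),\qquad m_1+2m_2+\cdots+km_k=m,
\end{equation}
see \cite{DL}. The forms $d\log(\ell_i/\ell_1)$ generate $\Omega(\log D)$ at every point.

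From now on $\bP^n=\bP(V)$ is the space of lines in $V=\C^{n+1}$.

\begin{defn}\label{defF}
Let $\ell=(\ell_1,\ldots,\ell_q)$ be a tuple of non-zero linear forms on $V$. Let $I_i$ be the ideal $(\ell_i(x),\ell_i(y))$ in the ring of polynomials on $V\times V$. We denote by $\cF_\ell(d,m,\mu)$ the space of polynomials $F(x,y)$, homogeneous of total degree $d$ and of degree $m$ in $y$, such that
$$
F(x,y+tx)=F(x,y)\ \text{ for all }t\in\C,\qquad F\in I_1^\mu\cap\cdots\cap I_q^\mu .
$$
\end{defn}

\begin{lemma}\label{lemF}
(i) The set of $\ell$ with $\cF_\ell(d,m,\mu)\ne0$ is Zariski closed in $(V^*\setminus0)^q$.

(ii) If $\ell$ is in general position and $0\ne F\in\cF_\ell(d,m,\mu)$, then
$$
\sigma_F=\frac{F(x,dx)}{\ell_1(x)^\mu\cdots\ell_q(x)^\mu}
$$
is a non-zero section of $S^m\Omega(\log D)\otimes\cO(d-q\mu)$.

(iii) In the situation of (ii), let $f:(\C,0)\to\bP^n$ be a holomorphic germ with image not in $D$. Then $f^*\sigma_F$ has a pole of order at most $\mu\cdot\#\{i\mid f(0)\in H_i\}$.
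\end{lemma}

\begin{proof}
(i) The group $GL(V)$ is transitive on $V^*\setminus 0$, so each condition $F\in I_i^\mu$ defines a subbundle of a trivial bundle. The dimension of the intersection of their fibers is upper semicontinuous.

(ii) For a function $u$ we have $F(ux,u\,dx+x\,du)=u^dF(x,dx)$. Hence $F(x,dx)$ is a non-zero section of $S^m\Omega\otimes\cO(d)$. Near a point lying on $H_i$ only, in an affine chart with coordinate $z=\ell_i$, it can be written as
\begin{equation}\label{eqLocal}
F(x,dx)=\sum_{j=0}^{\mu}z^{\mu-j}(dz)^j\,\sigma_j
\end{equation}
with holomorphic symmetric forms $\sigma_j$. So $\sigma_F$ is logarithmic outside a set of codimension two, and therefore everywhere.

(iii) Lift $f$ to $V\setminus0$, and let $J=\{i\mid \ell_i(f(0))=0\}$. The forms $\ell_i$, $i\in J$, are independent. The corresponding ideals $I_i$ are thus generated by disjoint sets of coordinates, and $F\in\prod_{i\in J}I_i^\mu$. Hence $F(f,f')$ vanishes to order at least $\mu\sum_{i\in J}(\operatorname{ord}\ell_i(f)-1)$.
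\end{proof}

Let $\Fl$ be the variety of flags $L\subset S\subset V$ with $\dim L=1$ and $\dim S=2$. It has dimension $N=2n-1$. A pair $(x,y)$ of independent vectors defines the flag $\C x\subset\C x+\C y$. Put
$$
\cO(\alpha,\beta)=L^{-\alpha}\otimes(\det S)^{-\beta}.
$$
The dependent pairs have codimension $n\ge2$ in $V\times V$. So the sections of $\cO(\alpha,\beta)$ are the polynomials $F(x,y)$ of total degree $\alpha+2\beta$ and degree $\beta$ in $y$ which are invariant under $y\mapsto y+tx$.

We give $V$ its standard Hermitian norm. We identify real $(1,1)$-forms with Hermitian forms, and write $\cH u$ for the Levi form of a function $u$. The curvature forms of $\cO(1,0)$ and $\cO(0,1)$ are
$$
\omega_1=\cH\log\|x\|^2,\qquad \omega_2=\cH\log\|x\wedge y\|^2 .
$$
At a given flag, choose an orthonormal basis $x_0,y_0$ of $S$ with $x_0\in L$. Each tangent vector is represented by a unique curve
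\begin{equation}\label{eqCurve}
x(t)=x_0+t(sy_0+\xi),\qquad y(t)=y_0+t\zeta,\qquad s\in\C,\quad \xi,\zeta\in S^\perp .
\end{equation}
In these coordinates,
$$
\omega_1=|s|^2+\|\xi\|^2,\qquad\omega_2=\|\xi\|^2+\|\zeta\|^2 .
$$

\section{Random hyperplane arrangements}\label{secRandom}

The goal of this section is the following existence result. It holds for all arrangements, although its proof uses a random one.

\begin{proposition}\label{propExist}
For every $0<\eta\le1/8$ there is a positive integer $K$ with the following property. If $n\ge2$ and $q\ge Kn/\eta$, then there are positive integers $\mu$ and $d\le14\eta q\mu$ such that
$$
\cF_\ell(d,\,3Kn\mu,\,\mu)\ne0\qquad\text{for all }\ell\in(V^*\setminus0)^q.
$$
\end{proposition}

We use the holomorphic Morse inequalities in the following form.

\begin{theorem}[\cite{Dem85}]\label{thmMorse}
Let $\mathscr L$ be a line bundle on a compact complex manifold of dimension $N$, with a smooth metric of curvature $\Theta$. Suppose that the integral of $\Theta^N$ over the set where $\Theta$ has at most one negative eigenvalue is positive. Then $\mathscr L$ is big.
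\end{theorem}

Fix $\eta$, an integer $K$ to be chosen later, and $q\ge Kn/\eta$. Put
$$
M=Kn,\qquad \delta=M/q\le\eta,\qquad \alpha=\lceil7\eta q\rceil,\qquad\beta=3M .
$$
Since $\eta q\ge M\ge1$, we have
\begin{equation}\label{eqAB}
\alpha\le8\eta q\le q,\qquad \alpha+2\beta\le14\eta q .
\end{equation}
Eigenvalues and determinants of Hermitian forms on $\Fl$ will be taken with respect to
$$
\omega=q\,\omega_1+M\omega_2=q|s|^2+(q+M)\|\xi\|^2+M\|\zeta\|^2 .
$$

Choose a smooth function $p:[0,\infty)\to[0,1]$ which is $0$ near $0$, is $1$ on $[1,\infty)$, and satisfies $0\le p'\le2$. Let $\psi(t)=\int_0^tp(r)\,dr/r$. For a non-zero linear form $l$, define the following functions on the open subset of $\Fl$ where $l|_S\ne0$:
$$
\tau_l=\frac{\|l|_L\|^2}{\|l|_S\|^2}\in[0,1],\qquad \phi_l=\log\|l|_S\|^2+\psi(\tau_l/\delta).
$$
To a tuple $\ell$ we attach the form
$$
\Theta=\alpha\,\omega_1+\beta\,\omega_2+\sum_{i=1}^q\cH\phi_{\ell_i}.
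$$
Let $\rho=\det\Theta$ at the points where $\Theta$ has at most one negative eigenvalue, and $\rho=0$ elsewhere.

\begin{lemma}\label{lemMorse}
If $\int_\Fl\rho\,\omega^N>0$, then $\cF_\ell((\alpha+2\beta)\mu,\beta\mu,\mu)\ne0$ for some $\mu\ge1$.
\end{lemma}

\begin{proof}
Each $\ell_i|_S$ is a section of the bundle $S^*$. Take a smooth projective modification $Y\to\Fl$ on which its zero scheme is a Cartier divisor $Z_i$, for every $i$. Locally on $Y$, the section $\ell_i|_S$ is an equation $z_i$ of $Z_i$ times a nowhere vanishing section. So $\tau_{\ell_i}$ and $\phi_{\ell_i}-\log|z_i|^2$ are smooth. It follows that
$$
|F|^2\,\|x\|^{-2\alpha}\,\|x\wedge y\|^{-2\beta}\exp\Big(-\sum_i\phi_{\ell_i}\Big)
$$
defines a smooth metric on $\mathscr L=\cO(\alpha,\beta)\otimes\cO_Y(-\sum Z_i)$. Its curvature equals $\Theta$ on a dense Zariski open set. By Theorem \ref{thmMorse}, some power $\mathscr L^\mu$ has a non-zero section $F$. This is a section of $\cO(\alpha\mu,\beta\mu)$ whose norm is $O(\|\ell_i|_S\|^\mu)$ for each $i$. Thus $F$ vanishes to order $\mu$ at the independent pairs in $\ker\ell_i\times\ker\ell_i$. These pairs are dense in that linear space, so $F\in I_i^\mu$.
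\end{proof}

We compute $\Theta$ at a fixed flag, in the coordinates (\ref{eqCurve}). For a linear form $l$ write
$$
A=l(x_0),\qquad B=l(y_0),\qquad R=|A|^2+|B|^2,\qquad\tau=|A|^2/R,\qquad \gamma=l|_{S^\perp}.
$$
If $AB\ne0$, define a linear form on the tangent space by
$$
W=\frac{\bar B}{BR}\,\gamma(B\xi-A\zeta).
$$

\begin{lemma}\label{lemCurv}
If $AB\neq0$, then
$$
\cH\phi_l=-p\,\omega_1+(1-p)\big(|W|^2-\omega'\big)+\frac{(1-\tau)\,p'}{\delta}\,|s+W|^2 ,
$$
where $p$ and $p'$ are evaluated at $\tau/\delta$, and $\omega'$ is a Hermitian form with $0\le\omega'\le\omega_2$.
\end{lemma}

\begin{proof}
Put $w=l(x)y-l(y)x$, and
$$
u=\log\|l|_L\|^2=\log\frac{|l(x)|^2}{\|x\|^2},\qquad v=\log\|l|_S\|^2=\log\frac{\|w\|^2}{\|x\wedge y\|^2}.
$$
Since $\phi_l=v+\psi(e^{u-v}/\delta)$, the chain rule gives
\begin{equation}\label{eqChain}
\cH\phi_l=p\,\cH u+(1-p)\,\cH v+\frac\tau\delta\,p'\,|\partial(u-v)|^2 .
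\end{equation}
Write $X=\gamma(\xi)$ and $Z=\gamma(\zeta)$. Along (\ref{eqCurve}), at $t=0$, the functions $\|x\|^2$ and $\|x\wedge y\|^2$ are stationary, and
$$
w=Ay_0-Bx_0,\qquad \dot w=Xy_0-Zx_0+A\zeta-B\xi .
$$
Hence $\partial u=(sB+X)/A$ and $\partial v=(X\bar A+Z\bar B)/R$. Subtracting,
$$
\partial(u-v)=\frac BA\,(s+W),\qquad\text{so}\qquad \tau\,|\partial(u-v)|^2=(1-\tau)\,|s+W|^2 .
$$
Next, $\cH u=-\omega_1$. By the identity $(|X|^2+|Z|^2)R-|X\bar A+Z\bar B|^2=|BX-AZ|^2$,
$$
\cH v=\frac{\|\dot w\|^2R-|\langle\dot w,w\rangle|^2}{R^2}-\omega_2=|W|^2-\omega',\qquad \omega'=\omega_2-\frac{\|B\xi-A\zeta\|^2}{R}.
$$
The Cauchy--Schwarz inequality gives $0\le\omega'\le\omega_2$. Now substitute in (\ref{eqChain}).
\end{proof}

We now let $\ell_1,\ldots,\ell_q$ be independent standard complex Gaussian linear forms, and keep the flag fixed. For each form, the variables $\tau$, $R$, $\arg A$, $\arg B$, $\gamma$ are independent. The variable $\tau$ is uniform on $[0,1]$, the two arguments are uniform, $R$ has density $re^{-r}$ on $(0,\infty)$, and $\gamma$ is a standard Gaussian in $\C^{n-1}$. Let
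$$
J=\{i\mid\tau_i<\delta\},\qquad j=\#J .
$$
Then $j$ is a binomial variable with mean $M$. By Lemma \ref{lemCurv}, $\cH\phi_{\ell_i}=-\omega_1$ for $i\notin J$.

\begin{lemma}\label{lemPos}
We have $\Theta\ge\eta\,\omega$ with probability at least $1-\kappa^n$, where $\kappa$ depends only on $\eta$ and $K$, and $\kappa\to0$ as $K\to\infty$.
\end{lemma}

\begin{proof}
For a form with $\tau<\delta$, put $\lambda=\sqrt{(1-\tau)p'}\,(s+W)$ if $R\ge\eta$, and $\lambda=0$ if $R<\eta$. Lemma \ref{lemCurv} gives
\begin{equation}\label{eqLower}
\Theta\ \ge\ (\alpha-q)\,\omega_1+(\beta-j)\,\omega_2+\frac1\delta\sum_{i\in J}|\lambda_i|^2 .
\end{equation}
We condition on $J$. The linear forms $\lambda_i$, $i\in J$, are then independent and identically distributed, and $\tau_i/\delta$ is uniform on $[0,1]$.

First we estimate their covariance. Given $A$ and $B$, the value of $W$ on a fixed tangent vector is a centered complex Gaussian of variance $\|B\xi-A\zeta\|^2/R^2$. Averaging over the arguments of $A$ and $B$, we get
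$$
\bE\big(|s+W|^2\ \big|\ \tau,R\big)=|s|^2+\frac{(1-\tau)\|\xi\|^2+\tau\|\zeta\|^2}{R}.
$$
We have $\int_0^1p'=1$, $\Pr(R\ge\eta)\ge e^{-\eta}$, and $\bE(R^{-1}\mathbf 1_{R\ge\eta})=e^{-\eta}$. Therefore
\begin{equation}\label{eqMean}
\bE|\lambda|^2\ \ge\ (1-\delta)^2e^{-\eta}\,\omega_1\ \ge\ (1-3\eta)\,\omega_1 .
\end{equation}

Next we show concentration. On the sphere $\{\omega=q\}$ of the tangent space, we have $|s|\le1$, $\|\xi\|\le1$ and $\delta\|\zeta\|^2\le1$. If $\tau<\delta$ and $R\ge\eta$, then $\|B\xi-A\zeta\|\le2\sqrt R$ and the variance of $W$ is at most $4/\eta$. So at a fixed point of this sphere,
$$
|\lambda|\le\sqrt2\,\big(1+2\eta^{-1/2}|G|\big)
$$
for a standard complex Gaussian $G$. By Bernstein's inequality for subexponential variables \cite[\S2.8]{Ve}, the Hermitian form
$$
Q=\frac1j\sum_{i\in J}|\lambda_i|^2-\bE|\lambda|^2
$$
satisfies $|Q|\le\eta/2$ at that point, except with probability $2e^{-cj}$. Here $c>0$ depends only on $\eta$. The unit sphere of $\C^N$ has a $1/4$-net with at most $9^{2N}$ points, and the maximum of the absolute value of a Hermitian form on the sphere is at most twice its maximum on the net \cite[\S\S4.2, 4.4]{Ve}. Hence $Q\ge-(\eta/q)\,\omega$, except with probability $2\cdot9^{4n}e^{-cj}$.

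Finally, by the Chernoff bound, $|j-M|\le\eta M$ except with probability $2e^{-\eta^2M/3}$. When both events occur, (\ref{eqMean}) gives
$$
\frac1\delta\sum_{i\in J}|\lambda_i|^2\ \ge\ \frac jM\big((1-3\eta)\,q\,\omega_1-\eta\,\omega\big)\ \ge\ (1-4\eta)\,q\,\omega_1-2\eta\,\omega .
$$
Then (\ref{eqLower}) gives $\Theta\ge3\eta q\,\omega_1+M\omega_2-2\eta\,\omega\ge\eta\,\omega$. The total probability of failure is at most
$$
2e^{-\eta^2Kn/3}+2\cdot9^{4n}e^{-cKn/2}\le\kappa^n,\qquad\text{where }\ \kappa=2e^{-\eta^2K/3}+2\cdot9^4e^{-cK/2}.\qedhere
$$
\end{proof}

The determinant of $\Theta$ is unbounded, so we must also control its contribution on the exceptional event. It is essential that the constant below does not depend on $K$.

\begin{lemma}\label{lemMoment}
There is an absolute constant $c_1$ such that $\bE|\det\Theta|^{3/2}\le c_1^n$ whenever $K\ge c_1$.
\end{lemma}

\begin{proof}
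For $i\in J$, Lemma \ref{lemCurv} and the bound $p'\le2$ give
$$
-\omega_1-\omega_2\ \le\ \cH\phi_{\ell_i}\ \le\ \frac4\delta\,\omega_1+\frac5\delta\,|W_i|^2 .
$$
Put $b=3+4j/M$ and $P=\frac5\delta\sum_{i\in J}|W_i|^2$. Using (\ref{eqAB}), we obtain $-b\,\omega\le\Theta\le b\,\omega+P$. By the min-max principle, each eigenvalue of $\Theta$ is bounded in absolute value by the corresponding eigenvalue of $b\,\omega+P$. Together with Hadamard's inequality for the Gram matrix of the $W_i$, this yields
$$
|\det\Theta|\le b^N\det(\omega+P)\le b^N\prod_{i\in J}\Big(1+\frac5\delta\|W_i\|_\omega^2\Big).
$$
For a form with $\tau<\delta$, we have
$$
\frac5\delta\|W\|^2_\omega=\frac{5\|\gamma\|^2}{\delta R}\Big(\frac{1-\tau}{q+M}+\frac\tau M\Big)\le\frac{10}K\,\Gamma,\qquad\text{where }\ \Gamma=\frac{\|\gamma\|^2}{nR}.
$$
Now $\bE\|\gamma\|^4=n(n-1)$, $\bE R^{-1}=1$ and $\bE R^{-3/2}=\sqrt\pi$. Hence $\bE\,\Gamma\le1$ and $\bE\,\Gamma^{3/2}\le\sqrt\pi$. Since $(1+t)^{3/2}\le1+3t+3t^{3/2}$ for $t\ge0$, there is an absolute constant $c_0$ with
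$$
\bE\,(1+10\Gamma/K)^{3/2}\le e^{c_0/K}.
$$
Moreover $b\le4e^{j/M}$, so $b^{3N/2}\le64^ne^{3j/K}$. The $\Gamma_i$ are independent of each other and of $J$. Thus, for $K\ge c_0+3$,
$$
\bE|\det\Theta|^{3/2}\le64^n\,\bE\,e^{(c_0+3)j/K}\le64^n\exp\big(M(e^{(c_0+3)/K}-1)\big)\le\big(64\,e^{2(c_0+3)}\big)^n.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{propExist}]
Choose $K\ge c_1$, depending only on $\eta$, so that $\kappa\le1/2$ and $c_1^{2/3}\kappa^{1/3}<\eta^2/2$. On the event of Lemma \ref{lemPos} we have $\rho\ge\eta^{N}\ge\eta^{2n}$. On its complement we use $\rho\ge-|\det\Theta|$, H\"older's inequality, and Lemma \ref{lemMoment}. This gives
$$
\bE\rho\ \ge\ \eta^{2n}(1-\kappa^n)-\big(c_1^{2/3}\kappa^{1/3}\big)^n\ >\ 0 .
$$
This estimate and the bound of Lemma \ref{lemMoment} hold at every flag. By Fubini's theorem, $\bE\int_\Fl\rho\,\omega^N>0$. So Lemma \ref{lemMorse} applies to a set of tuples $\ell$ of positive measure. There are countably many values of $\mu$, so one of them works on a set of positive measure. Such a set is Zariski dense, and by Lemma \ref{lemF} (i) the same $\mu$ works for all $\ell$. We take $d=(\alpha+2\beta)\mu$ and use (\ref{eqAB}).
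\end{proof}

\section{Hyperplane arrangements in general position}\label{secGP}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Apply Proposition \ref{propExist} with $\eta=1/28$. For $q\ge28Kn$, Lemma \ref{lemF} (ii) gives a non-zero section of $S^m\Omega(\log D)\otimes\cO(-a)$ with $m=3Kn\mu$ and $a\ge q\mu/2$. Hence $\theta_1(\Aa)\ge q/(6Kn)$.

The bundle $\Omega(\log D)$ has slope $(q-n-1)/n$. It is a Steiner bundle of rank $n$, and is therefore stable \cite{DK,BS}. In characteristic zero, tensor products and symmetric powers of semistable bundles are semistable. So the bundles (\ref{eqGr}) are semistable, of slope at most $m(q-n-1)/n$. A non-zero map $\cO(a)\to E_{k,m}$ induces a non-zero map to one of them. Hence $a\le m(q-n-1)/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmPants}]
By (\ref{eqCartan}), we only need the upper bound. Let $P$ be a non-zero section of $E_{k,m}\otimes\cO(-a)$. We may assume that $k\ge n$, that $V=\{x\in\C^{n+2}\mid\sum x_i=0\}$, and that $\ell_i=x_i$. Consider the vector bundle over $V\setminus0$
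$$
\mathcal J=\{(x,b_1,\ldots,b_k)\mid x\in V\setminus0,\ b_s\in x^\perp\},\qquad x^\perp=\Big\{b\in\C^{n+2}\ \Big|\ \sum_ix_ib_i=0\Big\}.
$$
Over the set where all $x_i\ne0$, the formulas $b_{s,i}=x_i^{(s)}/x_i$ identify $\mathcal J$ with the space of $k$-jets in $V$. For an affine coordinate $z=x_i/x_{i'}$, the quotient $z^{(s)}/z$ is a polynomial in the entries of $b_1,\ldots,b_s$. Hence $P$ defines a non-zero regular function on the whole of $\mathcal J$. It has degree $-a$ in $x$, and weight $m$ when $b_s$ has weight $s$.

We evaluate this function on a family of points of $\mathcal J$ depending on $t\in\C^2\setminus0$. Put $b_0=(1,\ldots,1)$. For $1\le s\le n$, let $b_s(t)$ be a vector of general binary forms of degree $s$. For a fixed $t$, the vectors $b_0,b_1(t),\ldots,b_n(t)$ are dependent only on a set of codimension two in the space of choices. As $[t]$ varies in $\bP^1$, a general choice makes them independent for all $t\ne0$. Let $x(t)$ be the vector of signed maximal minors of the matrix with these rows. Its entries are forms of degree $\binom{n+1}2$, we have $x(t)\in V\setminus0$, and $b_0,\ldots,b_n(t)$ is a basis of $x(t)^\perp$. For $n<s\le k$, put
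$$
b_s(t)=\sum_{r=0}^n c_{s,r}(t)\,b_r(t),
$$
with general binary forms $c_{s,r}$ of degree $s-r$.

As the choices vary, the value of this family at $t=(1,0)$ runs, up to scaling $x$, over a dense subset of $\mathcal J$. So for a general choice, $P(x(t),b_1(t),\ldots,b_k(t))$ is a non-zero regular function on $\C^2\setminus0$. It is therefore a polynomial, and it is homogeneous of degree $m-a\binom{n+1}2$. This degree must be non-negative.
\end{proof}

\section{General hyperplane arrangements}\label{secGen}

We now remove the base points over $U$. Differentiating $F$ with respect to $x$ or $y$ would lower its multiplicity along all the hyperplanes at once. Differentiating with respect to one form $\ell_i$ lowers only one multiplicity.

\begin{lemma}\label{lemDiff}
Suppose that $\cF_\ell(d,m,\mu)\ne0$ for all $\ell\in(V^*\setminus0)^q$. Then there is a $GL(V)$-stable dense Zariski open set $\mathcal B\subset(V^*\setminus0)^q$ with the following property. For every $\ell\in\mathcal B$ and every pair of independent vectors $x_0,y_0$ with all $\ell_i(x_0)\ne0$, some element of $\cF_\ell(2d,m,\mu)$ does not vanish at $(x_0,y_0)$.
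\end{lemma}

\begin{proof}
Consider the tuples whose first $n+1$ forms are the coordinates of $V$. On a dense open set $\mathcal B_0$ of such tuples, the spaces $\cF_\ell(d,m,\mu)$ form a vector bundle with a nowhere vanishing regular section $F(x,y;\ell)$. The map $(\ell,g)\mapsto\ell\circ g$ identifies $\mathcal B_0\times GL(V)$ with a dense open set $\mathcal B$. We extend $F$ to $\mathcal B$ so that
\begin{equation}\label{eqEquiv}
F(x,y;\ell\circ g)=F(gx,gy;\ell).
\end{equation}
Then $F(\,\cdot\,,\cdot\,;\ell)$ is a non-zero element of $\cF_\ell(d,m,\mu)$ for all $\ell\in\mathcal B$.

Fix $\ell$, $x_0$, $y_0$ as in the statement. The pairs $(gx_0,gy_0)$ are dense in $V\times V$. So $F(gx_0,gy_0;\ell)$ is a non-zero polynomial of degree $d$ in $g$, and it vanishes to order at most $d$ at the identity. By (\ref{eqEquiv}), the function $F(x_0,y_0;\cdot\,)$ on $\mathcal B$ vanishes to order at most $d$ at $\ell$. Hence there is a partial derivative $\partial$, of order $\nu_i$ in the coefficients of the $i$-th form, such that
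$$
\nu=\nu_1+\cdots+\nu_q\le d,\qquad \partial F(x_0,y_0;\ell)\ne0 .
$$

Locally on $\mathcal B$ we can complete $\ell_i$ to a system of coordinates on $V$, and write
$$
F=\sum_{r=0}^\mu\ell_i(x)^r\,\ell_i(y)^{\mu-r}\,G_r(x,y;\ell)
$$
with $G_r$ regular. By the Leibniz rule, $\partial F\in I_i^{\max(\mu-\nu_i,0)}$. Also, $\partial F$ has the same degrees as $F$ and is invariant under $y\mapsto y+tx$. Therefore
$$
\ell_1(x)^{d-\nu}\cdot\prod_{i=1}^q\ell_i(x)^{\nu_i}\cdot\partial F(x,y;\ell)
$$
belongs to $\cF_\ell(2d,m,\mu)$. It does not vanish at $(x_0,y_0)$.
\end{proof}

Theorem \ref{thmGen} follows from Lemma \ref{lemF} (ii) and the next result, with $a=q\mu-d$.

\begin{theorem}\label{thmGen2}
For every $0<\epsilon<1$ there is a constant $C_\epsilon$ with the following property. If $n\ge 2$ and $q\ge C_\epsilon n$, there are positive integers $\mu$, $m\le C_\epsilon n\mu$ and $d\le\epsilon q\mu$ such that, for a general arrangement, the differentials $\sigma_F$ with $F\in\cF_\ell(d,m,\mu)$ have no common zero among the non-zero tangent vectors of $U$.
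\end{theorem}

\begin{proof}
Apply Proposition \ref{propExist} with $\eta=\epsilon/28$, and then Lemma \ref{lemDiff}. One can take $C_\epsilon=K/\eta$.
\end{proof}

\section{Curves, orbifolds, and Gauss maps}\label{secApp}

We keep the notation of Theorem \ref{thmGen2}, and put $a=q\mu-d$. Let $f$ be a non-constant holomorphic map from a connected Riemann surface to $\bP^n$, with image not in $D$. Then $f^*\sigma_F\ne0$ for some $F$. If the source is the plane or the disc, we lift $f$ to $V\setminus0$ and write
$$
h=\frac{F(f,f')}{\prod_i\ell_i(f)^\mu}\not\equiv0,\qquad \varphi_i=\frac{\ell_i(f)}{\ell_1(f)} .
$$
The forms $d\log(\ell_i/\ell_1)$ generate $\Omega(\log D)$, and $\bP^n$ is compact. Hence there is a constant $c$ with
\begin{equation}\label{eqBound}
|h|\cdot\|f\|^a\le c\,\max_i|\varphi_i'/\varphi_i|^m .
\end{equation}

\begin{proof}[Proof of Corollary \ref{corSMT}]
(i) By Jensen's formula and Lemma \ref{lemF} (iii), the mean of $\log|h|$ on the circle of radius $r\ge1$ is at least $-\mu\sum_iN_f^{[1]}(r,H_i)+O(1)$. By (\ref{eqBound}) and the lemma on the logarithmic derivative, it is at most $-aT_f(r)+o(T_f(r))$ outside a set of finite measure. Divide by $\mu$.

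(ii) By Lemma \ref{lemF} (iii), $f^*\sigma_F$ is a non-zero holomorphic section of a line bundle of degree
$$
m(2g-2)-a\deg f+\mu\sum_i\#f^{-1}(H_i).
$$
This degree is non-negative. Again divide by $\mu$.
\end{proof}

We recall the orbifold cotangent bundle from \cite{CDR}. Let $\pi:X\to\bP^n$ be a smooth finite cover adapted to $\Delta$; in particular, a local equation $z$ of $H_i$ has locally an $e_i$-th root on $X$ if $e_i<\infty$. The bundle $\Omega(\pi,\Delta)\subset\pi^*\Omega(\log D)$ is generated by $\pi^*\Omega$ and the forms $z^{1/e_i}\,dz/z$, where $1/\infty=0$. It is \emph{ample modulo the boundary} if the augmented base locus of its tautological line bundle lies over $D$.

\begin{proof}[Proof of Corollary \ref{corOrb}]
Take $\epsilon=1/4$ and $C=\max(C_{1/4},8)$.

(i) Replacing each $F$ by $F^2$, we may assume that $\mu$ is even. For $0\le j\le\mu$,
$$
z^{-\mu/2}\cdot z^{\mu-j}(dz)^j=z^{\mu/2-j/e_i}\,\big(z^{1/e_i}\,dz/z\big)^j,
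$$
and the exponent $\mu/2-j/e_i$ is non-negative. By (\ref{eqLocal}), the forms $F(x,dx)/\prod_i\ell_i(x)^{\mu/2}$ are sections of $S^m\Omega(\pi,\Delta)\otimes\pi^*\cO(d-q\mu/2)$, first outside codimension two and hence everywhere. They have no common zero over $U$ in the projectivized bundle. Since $d-q\mu/2<0$ and $\pi^*\cO(1)$ is ample, the augmented base locus lies over $D$.

(ii) Let $\Lambda$ be an intersection of $n-n'$ hyperplanes of $\Aa$, with $1\le n'\le n$. The other hyperplanes cut out on $\Lambda\simeq\bP^{n'}$ an arrangement of $q'=q-n+n'\ge Cn'$ hyperplanes in general position. If $\Aa$ is general, then so are all these finitely many arrangements.

Suppose that $f$ is not constant, and let $\Lambda$ be the intersection of the hyperplanes of $\Aa$ containing its image. Apply Corollary \ref{corSMT} (i) in $\Lambda$, or Nevanlinna's second main theorem if $n'=1$. Since there are no simple zeros, we get
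$$
\tfrac34\,q'\,T_f(r)\le\tfrac12\,q'\,T_f(r)+o(T_f(r))
$$
outside a set of finite measure, which is impossible. An entire curve in the Fermat cover projects to such a map $f$, and the projection is finite. So the cover contains no entire curve, and it is hyperbolic by Brody's theorem.
\end{proof}

The last proof follows the method of Fujimoto \cite{Fu}, in the form for jet differentials used by Huynh \cite{Hu}.

\begin{proof}[Proof of Corollary \ref{corGauss}]
Take $\epsilon=1/2$ and $q\ge13\,C_{1/2}\,n$, so that $a>6m$ and $q\ge 2n+1$. Suppose that the Gauss map omits $D$. Pass to the universal cover of the surface, with conformal coordinate $z$. The Gauss map is non-constant. It is given by the derivative $f$ of the immersion with respect to $z$, and the metric is $2\|f\|^2|dz|^2$. By Corollary \ref{corSMT} (i), the cover is not the plane, so it is the unit disc. The function $h$ is holomorphic.

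The complement of at least $2n+1$ hyperplanes in general position is hyperbolically embedded \cite{Gr}. So the Fubini--Study derivative of the Gauss map is $O(1/(1-|z|))$, and $T_f(r)=O(\log\frac1{1-r})$ as $r\to1$. The functions $\varphi_i$ have no zeros or poles, and the mean of $\big|\log|\varphi_i|\big|$ on the circle of radius $r$ is at most $2T_f(r)+O(1)$. Differentiating the Poisson formula with $r=(1+|z|)/2$, we get $\varphi_i'/\varphi_i=O((1-|z|)^{-3})$. Now (\ref{eqBound}) and $a>6m$ give
$$
\int_{|z|<1}|h|^{2/a}\,\|f\|^2<\infty .
$$
By a theorem of Yau \cite{Ya}, a non-negative subharmonic function in $L^2$ on a complete manifold is constant. Hence $|h|^{1/a}$ is constant. A complete simply connected surface of non-positive curvature has infinite area, so $h=0$. This is a contradiction.
\end{proof}

\begin{remark}\label{rmkSharp}
(i) If $q\le2n$, then $\Omega(\log D)$ is generated by at most $2n-1$ sections. Its tautological line bundle lives on a variety of dimension $2n-1$ and is pulled back from $\bP^{2n-2}$. So neither $\Omega(\log D)$ nor $\Omega(\pi,\Delta)$ is big.

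(ii) General position is not enough for Theorem \ref{thmGen}. Any $q$ distinct osculating hyperplanes of a rational normal curve are in general position. The curve has degree $n$ and meets each of them in one point, so it violates the inequality of Corollary \ref{corSMT} (ii) for $\epsilon<1/2$.
\end{remark}

\end{document}
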